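# The Turnpike problem can be solved in expected polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Turnpike (or Partial Digest) problem asks for $n$ points on a line with a given multiset of pairwise distances. Whether it is efficiently solvable or NP-hard has been open for more than thirty years. We give an algorithm that lists all solutions, never errs, and runs in expected polynomial time on every input. We also show that the related problem of rebuilding a weighted path from its splits is W[1]-hard in the number of distinct weights. This answers a question of Gaspers, Liedloff, Stein and Suchan.

## 1. Introduction

Gaspers, Liedloff, Stein and Suchan [GLSS] study how to rebuild a weighted tree from unlabeled lists of the weights of its parts. Their main theorem concerns the problem $\mathrm{WSR}_2$. Here one must find a path, given its vertex weights and its *splits*; the split of an edge is the weight of its lighter side. They prove that this problem is strongly NP-complete. In genome mapping it is called the *simplified* partial digest problem [BK].

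The central problem of this kind is the original partial digest problem, in which one is given the weights of *all* subpaths. Replacing a path by its set of prefix sums gives the usual formulation.

> **Turnpike.** Given a multiset of $\binom n2$ positive integers in binary, find a set $X$ of $n$ integers whose multiset of pairwise distances is the given one, or report that none exists.

### Previous results

- Rosenblatt and Seymour [RS] reduced Turnpike to polynomial factorization. As analyzed by Lemke and Werman [LW], this takes time polynomial in the largest distance, which can be exponential in the input length.
- Lemke, Skiena and Smith [LSS] gave an $O(2^n n\log n)$ backtracking algorithm. Zhang [Zh] showed that it does take exponential time on some inputs.
- The number of solutions, up to translation, is polynomial in $n$ [LSS].
- Polynomial algorithms are known for special classes of instances [Da] and for random sparse sets [JOH]. With measurement errors, the problem is NP-hard [CE].

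See [HD] for further background and [El] for recent work. To my knowledge, no earlier algorithm for binary inputs had a worst-case bound subexponential in $n$ and polynomial in the number of bits, and the problem was not known to lie in coNP.

### New results

**Theorem 1.** There is a randomized algorithm that, given a Turnpike instance, lists all solutions $X$ with $\min X=0$. Its output is always correct. On every input, its expected running time is polynomial in the input length.

Thus the decision problem lies in $\mathrm{ZPP}\subseteq \mathrm{NP}\cap\mathrm{coNP}$. It is not NP-hard unless $\mathrm{NP}=\mathrm{ZPP}$.

Theorem 1 follows from a result on exact sparse phase retrieval. For a rational function $Q$, write $\overline Q(x)=Q(1/x)$. A bar never denotes complex conjugation in this paper.

**Theorem 2.** Let $N\ge1$ and $\{0,N\}\subseteq S\subseteq\{0,\dots,N\}$. Let $D\in\mathbb Z[x^{\pm1}]$ be given by its nonzero terms, with extreme exponents $\pm N$ and constant term $n\geq 1$. A zero-error randomized algorithm lists all $P\in\mathbb Z[x]$ supported on $S$ with $P\overline P=D$. Its expected running time is polynomial in $n$ and the input length.

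The dependence on the sizes of the distances can be removed.

**Corollary 3.** Turnpike with real distances can be solved with an expected $\operatorname{poly}(n)$ number of real additions, real comparisons and bit operations.

For $\mathrm{WSR}_2$ with $k$ distinct weights, there are $n^{O(k)}$ algorithms [B+, GLSS], and a generalization is W[1]-hard [FGR]. Gaspers et al. ask whether $\mathrm{WSR}_2$ itself is fixed-parameter tractable. Section 8, which is independent of the rest, gives the answer.

**Theorem 4.** $\mathrm{WSR}_2$ is W[1]-hard parameterized by the number of distinct vertex weights, even with all numbers in unary.

I have not tried to make the exponent in Theorem 1 small. Whether the randomness can be removed remains open.

### The idea

At each root $z$ of $D$, a solution satisfies $P(z)=0$ or $P(1/z)=0$. Each alternative is a linear condition on the $|S|$ unknown coefficients. Over $\mathbb Q$, it assigns a whole irreducible factor of $D$ to $P$. By the Mahler measure argument of [LSS], only $O(\log n)$ factors present a real choice.

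The obstacle is that these factors can have exponential degree. Known algorithms find the low-degree factors of sparse polynomials [CKS, Le], while even testing two sparse polynomials for a common factor is NP-hard [Pl]. Lattice reduction applied to an approximation of $z$, as in [KLL], finds polynomials that are *small* at $z$. The usual proof that small means zero would need exponentially many digits.

We lift $P$ to the matrix $PP^{\mathsf T}$ and close the space of candidate matrices under a linear consistency test of degree four. On such a space, multiplication by a fixed rational quadratic form is injective, with a margin of only polynomially many bits. Multiplication by any nearby form is therefore injective too (Lemma 6). This turns approximate vanishing into exact vanishing, whatever the degree of $z$. Randomness serves only to find a useful, well-conditioned root.

## 2. Tools

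We write $\|Q\|_1$ for the sum of the absolute values of the coefficients of $Q$. "Roots" of Laurent polynomials are always nonzero. We use the following standard results.

**(T1)** Rational linear systems and linear programs can be solved in polynomial time, with solutions of polynomial bit length. A basis for the lattice of integer points in a rational subspace can be found in polynomial time [Sc].

**(T2)** Given a rational lattice of rank $r$ and a bound $b$, one can find in polynomial time independent lattice vectors of norm at most $2^r b$ whose span contains every lattice vector of norm at most $b$.

To see this, compute an LLL-reduced basis $v_1,\dots,v_r$ [LLL], with Gram–Schmidt vectors $v_i^*$. Keep $v_1,\dots,v_s$, where $s$ is the last index with $\|v_s^*\|\le b$, or $s=0$ if there is none. A lattice vector outside their span has norm greater than $b$. For $i\le s$ we have $\|v_i\|\le2^{(s-1)/2}\|v_s^*\|$.

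**(T3)** The Mahler measure of $F=a\prod(x-z_i)$ is $M(F)=|a|\prod\max(1,|z_i|)$. It is multiplicative and extends to Laurent polynomials. It satisfies $M(F)\le\|F\|_1$, and each coefficient of $F$ has modulus at most $2^{\deg F}M(F)$. Nonzero integer polynomials have $M(F)\ge1$.

Call a nonconstant irreducible $F\in\mathbb Z[x]$ with $F(0)\ne0$ *reciprocal* if its set of roots is closed under inversion. Otherwise, Smyth's theorem [Sm] gives $M(F)\ge\theta_0$, where $\theta_0=1.3247\ldots$ satisfies $\theta_0^3=\theta_0+1$. (The bound is trivial if the leading or constant coefficient is not $\pm1$.)

**(T4)** Consider a nonzero sum of at most $t$ terms $c_\alpha e^{\alpha s}$, with real frequencies $\alpha$ in an interval of length $w$. In a horizontal strip of height $h$ it has at most $t-1+wh/(2\pi)$ zeros, counted with multiplicity [PS, Part III, Problem 206.2].

**(T5)** All complex roots of a polynomial over $\mathbb Q(\mathrm i)$ can be approximated within $2^{-p}$ in time polynomial in $p$, the degree and the coefficient length [Pa].

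## 3. Spaces of candidates

Fix an instance of Theorem 2. Identify polynomials supported on $S$ with their coefficient vectors. A *solution* is a vector $P\in\mathbb Z^S$ with $P\overline P=D$.

Every solution has $\|P\|_2^2=n$, and hence $\|P\|_1\le n$. We may therefore assume $\|D\|_1\le n^2$. Put
$$m=|S|,\qquad t=m^2,\qquad \ell=m+n+\lceil\log_2N\rceil,\qquad B=2^t(n+1).$$
Each occurrence of "poly" stands for a fixed, effectively computable polynomial.

We work with symmetric rational $S\times S$ matrices under the Frobenius norm. Define
$$\pi(Y)=\sum_{k,l\in S}Y_{kl}x^{k-l},\qquad \lambda(Y)=\frac{\operatorname{tr}Y}{n},\qquad V_{\rm all}=\{Y:\pi(Y)=\lambda(Y)D\}.$$
A *space* is a $\mathbb Q$-subspace $V$ of $V_{\rm all}$. It *holds* a solution $P$ if $PP^{\mathsf T}\in V$. Every solution is held by $V_{\rm all}$ and satisfies $\lambda(PP^{\mathsf T})=1$ and $\|PP^{\mathsf T}\|=n$.

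We identify a complex quadratic form $f$ on $\mathbb C^S$ with the linear functional on symmetric matrices given by $f(PP^{\mathsf T})=f(P)$. In particular, $\lambda$ is a quadratic form. For linear forms $a,u$ we have $(au)(Y)=a^{\mathsf T}Yu$. Set
$$\|f\|_V=\sup\{|f(Y)|:Y\in V,\ \|Y\|\le1\}.$$

In the same way, a fully symmetric 4-tensor $T$ acts linearly on quartic forms, with $P^{\otimes4}$ acting by evaluation at $P$. Let $R(V)$ be the set of fully symmetric 4-tensors in $V\otimes V$. If $Y_1,\dots,Y_r$ is a basis of $V$ and $T=\sum T_{jk}Y_j\otimes Y_k\in R(V)$, then for quadratic forms $f,h$,
$$T(fh)=\sum_{j,k}T_{jk}\,f(Y_j)\,h(Y_k).\tag{1}$$
By full symmetry, this value depends only on the quartic form $fh$, not on how it is factored. In particular,
$$T(fh)=0\quad\text{whenever $f$ vanishes on $V$.}\tag{2}$$

Define $\partial T=\sum T_{jk}\lambda(Y_j)Y_k\in V$, so that $h(\partial T)=T(\lambda h)$. If $V$ holds $P$, then $P^{\otimes 4}\in R(V)$ and $\partial P^{\otimes4}=PP^{\mathsf T}$. So the subspace $\partial R(V)\subseteq V$ holds every solution that $V$ holds.

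**Definition.** A space $V$ is *reduced* if $\partial R(V)=V$ and $V$ has a basis of integer matrices of norm at most $B$. We always store such a basis with it.

**Lemma 5 (filtering).** There is a number $C=2^{\operatorname{poly}(\ell)}$ with the following property. Let $V$ be a space and let $\eta>0$ be rational. Let $h_1,\dots,h_q$ be complex quadratic forms, where $0\le q\le t^2$. Suppose we are given forms $\hat h_i$ over $\mathbb Q(\mathrm i)$ with $\|h_i-\hat h_i\|_V\le\eta$. In time polynomial in $\ell$ and the length of these data, we can compute a reduced space
$$U=\operatorname{Filter}(V;h_1,\dots,h_q)\subseteq V$$
such that:

1. $U$ holds every solution $P$ held by $V$ with $|h_i(P)|\le\eta$ for all $i$;
2. $\|h_i\|_U\le C\eta$ for all $i$.

*Proof.* Put $\eta'=t(n+1)\eta$. Identifying $\mathbb C$ with $\mathbb R^2$, consider the lattice
$$\{(Y,\hat h_1(Y)/\eta',\dots,\hat h_q(Y)/\eta'):Y\in V\cap\mathbb Z^{S\times S}\}.$$
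It has rank at most $t$. A solution as in item 1 has $|\hat h_i(P)|\le(n+1)\eta$, so it gives a lattice vector of norm at most $n+1$.

Apply (T2) with this bound. The first components of the resulting vectors are independent integer matrices $Y_k$ with $\|Y_k\|\le B$ and $|\hat h_i(Y_k)|\le B\eta'$. Their span $U_0$ satisfies item 1.

The Gram determinant of the $Y_k$ is at least 1. So each $Y_k$ has distance at least $B^{-t}$ from the span of the others. A matrix of norm at most 1 in $U_0$ therefore has coordinates of modulus at most $B^t$. This gives item 2 for $U_0$, with $C=1+t^2(n+1)B^{t+1}$.

Now obtain $U_{j+1}$ by applying the same construction, with no forms, to $\partial R(U_j)$. Then $U_{j+1}\subseteq\partial R(U_j)\subseteq U_j$, no held solution is lost, and the new basis again has norms at most $B$. After at most $t+1$ steps we have $U_{j+1}=U_j$. This space is reduced, and item 2 passes to subspaces. The bound on the bases prevents bit lengths from growing between steps. ∎

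The next lemma is the source of exactness.

**Lemma 6 (cancellation).** There is a number $\gamma=2^{-\operatorname{poly}(\ell)}$ with the following property. Let $V$ be reduced, and let $f,h$ be complex quadratic forms. Suppose that $\|f-\lambda\|_V\le\gamma$ and that $T(fh)=0$ for all $T\in R(V)$. Then $h$ vanishes on $V$.

*Proof.* Assume $V\neq 0$, and let $Y_1,\dots,Y_r$ be the stored basis. For each $i$ there is $T^{(i)}\in R(V)$ with $\partial T^{(i)}=Y_i$. These conditions form a rational linear system of size $\operatorname{poly}(\ell)$ in the coefficients $T^{(i)}_{jk}$. By (T1) we may take
$$\sum_{j,k}|T^{(i)}_{jk}|\le C'=2^{\operatorname{poly}(\ell)}.$$
Put $\gamma=1/(2BC')$. We have
$$h(Y_i)=T^{(i)}(\lambda h)=T^{(i)}\big((\lambda-f)h\big).$$
By (1), $\max_i|h(Y_i)|\le C'B\gamma\max_k|h(Y_k)|=\tfrac12\max_k|h(Y_k)|$. Hence every $h(Y_i)$ is zero. ∎

## 4. The unassigned part of $D$

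Let $V\neq0$ be reduced. Then $\lambda$ does not vanish on $V$, since otherwise $\partial R(V)=0$. Choose $Y^\circ\in V$ with $\lambda(Y^\circ)=1$.

Let $L(V)\subseteq\mathbb Q[x]$ be the span of the columns of all matrices in $V$. Let $G_V$ be the monic greatest common divisor of its members.

Since $V\subseteq L(V)\otimes L(V)$, the polynomial $D=\pi(Y^\circ)$ is a linear combination of products $Q\overline{Q'}$ with $Q,Q'\in L(V)$. Hence
$$\Delta_V=\frac{D}{G_V\overline{G_V}}$$
is a Laurent polynomial, and $\overline{\Delta_V}=\Delta_V$. It is the part of $D$ that $V$ has not yet assigned to $P$ or to $\overline P$.

Since $x^N$ occurs in $D$, some member of $L(V)$ has a nonzero constant term. So $G_V(0)\ne0$. Counted with multiplicity, $\Delta_V$ has $2\delta$ roots, where
$$\delta=N-\deg G_V.$$
If $0\ne U\subseteq V$ is reduced, then $G_V\mid G_U$ and $\Delta_U\mid\Delta_V$. The algorithm never computes $G_V$, $\Delta_V$ or $\delta$.

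The nonreciprocal irreducible factors of $D$ come in pairs with mutually inverse roots. Let $\mathcal F$ contain one factor from each pair, and define
$$\Phi(V)=\prod_{F\in\mathcal F}(1+\operatorname{ord}_F\Delta_V).$$

**Lemma 7.** For nonzero reduced spaces $U\subseteq V$, we have $1\le\Phi(U)\le\Phi(V)\le n^3$.

*Proof.* Only the last inequality needs proof. Let $k=\sum_{F\in\mathcal F}\operatorname{ord}_FD$. By (T3), $\theta_0^{2k}\le M(D)\le n^2$. Thus $\Phi(V)\le2^k\le\theta_0^{3k}\le n^3$. ∎

The roots of $\Delta_V$ may be exponentially rare among the roots of $D$. We deal with this by cutting the polynomials at a gap in their support, in the spirit of [CKS, Le].

**Lemma 8 (truncation).** Let $V$ be reduced with $\dim L(V)\ge2$. In time $\operatorname{poly}(\ell)$ we can find $c\in S$ with $1\le c\le m\delta$ and the following property. The map $\tau$ that deletes all terms of degree greater than $c$ acts on $L(V)$ as multiplication by a fixed nonzero $\psi\in\mathbb Q(x)$.

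*Proof.* Call $c\in S$ admissible if $(\tau Q)Q'=Q(\tau Q')$ for all $Q,Q'\in L(V)$. This can be tested on a basis by sparse multiplication. Take the least admissible $c$; note that $N$ is admissible.

Then $\psi=\tau Q/Q$ does not depend on the nonzero $Q\in L(V)$. It is nonzero because some $Q$ has a nonzero constant term. So $\tau$ is injective on $L(V)$, which forces $c\ge1$.

Let $c_0$ be the least element of $S$ with $S\cap(c_0,c_0+\delta]=\emptyset$. Then $c_0\le(m-1)\delta$. It remains to show that $c_0$ is admissible.

Write $Q=G_Vq$ and $Q'=G_Vq'$, where $\deg q,\deg q'\le\delta$. In the identity $Qq'=Q'q$, keep the terms of degree at most $c_0+\delta$. For truncation at $c_0$, this gives $(\tau Q)q'=(\tau Q')q$. Now multiply by $G_V$. ∎

Let $\tau Y$ be the matrix $Y$ with all rows and columns of index greater than $c$ set to zero. We can compute
$$A=\pi(\tau Y^\circ)=\psi\overline\psi D.$$
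It is nonzero, has at most $t$ terms, and has exponents in $[-c,c]$. Moreover,
$$\pi(\tau Y)=\lambda(Y)A\qquad(Y\in V).\tag{3}$$

For a nonzero reduced $U\subseteq V$, put $\Gamma_U=\psi G_U$. By Bézout's identity, $G_U$ is a $\mathbb Q[x]$-combination of members of $L(U)$. So $\Gamma_U$ is a $\mathbb Q[x]$-combination of members of $\tau L(U)$. In particular it is a polynomial, and
$$A=\Delta_U\,\Gamma_U\overline{\Gamma_U},\qquad \Gamma_V\mid\Gamma_U.\tag{4}$$

If $V$ holds a solution $P$, then $A=\tau P\cdot\overline{\tau P}$. In that case
$$A\in\mathbb Z[x^{\pm1}]\quad\text{and}\quad\|A\|_1\le n^2.\tag{5}$$
A space for which (5) fails can be discarded.

**In Sections 5 and 6, $V$ is reduced, $\dim L(V)\ge2$, and (5) holds.**

## 5. Finding a well-conditioned root

For a root $z$ of $A$, define linear forms $a_i,b_j$ on $\mathbb C^S$ and numbers $w_r$ by
$$(\tau Q)(ze^s)=\sum_i a_i(Q)s^i,\qquad (\tau Q)(z^{-1}e^{-s})=\sum_j b_j(Q)s^j,\qquad A(ze^s)=\sum_r w_rs^r.$$
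Equation (3) gives
$$\sum_{i+j=r}a_ib_j=w_r\lambda\quad\text{on }V.\tag{6}$$

The *test values* at $z$ are

- the numbers $w_r$ with $r<t$, and
- the numbers $(a_ib_j)(Y)$ with $i+j<t$ and $Y$ in the stored basis of $V$.

Let $K$ be a positive integer, to be chosen below, and put $\kappa=2^{-K}/t!$. Call $z$ *typical* if $c\,\big|\ln|z|\big|\le K$ and every nonzero test value has modulus at least $\kappa$.

**Lemma 9.** At most $c\cdot\operatorname{poly}(\ell)/K$ distinct roots of $A$ are not typical.

*Proof.* A polynomial $F$ with leading coefficient $a$ and constant coefficient $b\ne0$ satisfies
$$\prod_{F(z)=0}\max(|z|,|z|^{-1})=M(F)^2/|ab|.\tag{7}$$
Apply this to $A$ times a suitable power of $x$. We get $\sum_z\big|\ln|z|\big|\le4\ln n$. So at most $4c\ln n/K$ roots violate the first condition.

There are at most $t+t^3$ test values. Each has the form $Q(z)/t!$, where $Q\in\mathbb Z[x^{\pm1}]$ does not depend on $z$, has exponents in $[-c,c]$, and satisfies $\|Q\|_1\le2^{\operatorname{poly}(\ell)}$. Fix one such $Q\ne0$.

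Let $F$ be the primitive squarefree integer polynomial whose roots are the roots of $A$ at which $Q\ne0$. Then $\deg F\le2c$ and $M(F)\le M(A)\le n^2$. Let $a,b$ be its extreme coefficients. The resultant of $F$ and $x^cQ$ is a nonzero integer, so
$$1\le|a|^{2c}\prod_{F(z)=0}|z^cQ(z)|=|ab|^c\prod_{F(z)=0}|Q(z)|.$$
Also $\max(1,|Q(z)|)\le\|Q\|_1\max(|z|,|z|^{-1})^c$. Combining these facts with (7),
$$\prod_{F(z)=0}\max(1,|Q(z)|^{-1})=\frac{\prod\max(1,|Q(z)|)}{\prod|Q(z)|}\le\big(n^2\|Q\|_1\big)^{2c}.$$
Hence at most $2c\log_2(n^2\|Q\|_1)/K$ roots satisfy $0<|Q(z)|<2^{-K}$. Sum this bound over all $Q$. ∎

For an index $\nu\in\{0,\dots,7c-1\}$, put
$$z_\nu(s)=\exp\big((\mathrm i\nu+s)/c\big),\qquad E_\nu(s)=A(z_\nu(s)).$$
The function $E_\nu$ is an exponential sum with at most $t$ terms and frequencies in $[-1,1]$. Call $\nu$

- *clean* if $z_\nu(s)$ is typical for every zero $s$ of $E_\nu$ with $|\operatorname{Im}s|\le2$;
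- *lucky* if $\Delta_V(z_\nu(s))=0$ for some $s$ with $|\operatorname{Im}s|\le1$.

**Lemma 10.** A uniformly random index is lucky with probability at least $1/(4m^3)$. It fails to be clean with probability at most $\operatorname{poly}(\ell)/K$.

*Proof.* Every nonzero complex number equals $z_\nu(s)$ for some $\nu$ and some $s$ with $|\operatorname{Im}s|\le1$. By (T4), each $E_\nu$ has at most $t$ zeros in this strip, counted with multiplicity. By (4), $\Delta_V$ divides $A$, and it has $2\delta$ roots. So at least $2\delta/t$ indices are lucky. Since $c\le m\delta$, their proportion is at least $2/(7m^3)$.

Now fix $z\ne0$. If $z=z_\nu(s)$ with $|\operatorname{Im}s|\le2$, then $|c\theta-\nu|\le2$ for some argument $\theta$ of $z$. At most two values of $c\theta$ lie in $[-2,7c+1]$, so at most ten indices qualify. Lemma 9 gives the second claim. ∎

Put $J=16m^5n^3$. **Fix $K=\operatorname{poly}(\ell)$ so that a random index fails to be clean with probability at most $1/(4J)$.**

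Define the rectangles
$$\Omega=\{|\operatorname{Re}s|\le K,\ |\operatorname{Im}s|\le1\},\qquad \Omega^+=\{|\operatorname{Re}s|\le K+1,\ |\operatorname{Im}s|\le2\}.$$

**Lemma 11.** Given $\nu$ and $p\geq1$, we can compute in time $\operatorname{poly}(\ell,p)$ a list of numbers in $\mathbb Q(\mathrm i)$ such that:

1. every zero of $E_\nu$ in $\Omega$ is within $2^{-p}$ of a listed number;
2. every listed number is within $2^{-p}$ of a zero of $E_\nu$ in $\Omega^+$.

*Proof.* Write $E=E_\nu$. Let $s_0$ be any point within distance $1/2$ of $\Omega$.

First we bound some derivative of $E$ at $s_0$ from below. Choose one frequency $\alpha_0$ of $E$. Apply the operator $\prod_{\alpha\ne\alpha_0}(d/ds-\alpha)$, where $\alpha$ runs over the other frequencies. Only one term survives, and its modulus at $s_0$ is at least $c^{-t}e^{-K-1}$. The absolute values of the operator's coefficients sum to at most $2^t$. Hence, for some $r<t$,
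$$|E^{(r)}(s_0)|\ge\beta:=(2c)^{-t}e^{-K-1}.$$

Let $\xi>0$ be small. By truncating and rounding the Taylor series, compute a polynomial $g$ over $\mathbb Q(\mathrm i)$ with $|E-g|\le\xi$ on the disc $|s|\le K+3$. This takes time $\operatorname{poly}(\ell,\log(1/\xi))$, because the $k$th Taylor coefficient has modulus at most $n^2/k!$.

On this disc, both $|E|$ and $|g|$ are less than $H_0=2n^2e^{K+3}$. If $t!\,\xi\le\beta/2$, Cauchy's estimate gives $|g^{(r)}(s_0)|\ge\beta/2$.

Put $d=2^{-p-3}$. We claim that if $\varphi\in\{E,g\}$ and $|\varphi(s_0)|\le\xi$, then $\varphi$ has a zero within $d$ of $s_0$. Otherwise $\ln(H_0/|\varphi|)$ is positive and harmonic on that disc. Harnack's inequality then gives $|\varphi|\le H_0\xi^{1/3}$ on the concentric disc of radius $d/2$. By Cauchy's estimate,
$$\beta/2\le t!\,(2/d)^tH_0\,\xi^{1/3}.$$
This is false for a suitable $\xi=2^{-\operatorname{poly}(\ell,p)}$, which proves the claim.

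Use (T5) to approximate all roots of $g$ within $d$. List the approximations that lie within $2d$ of $\Omega$. The claim for $g$, applied at a zero of $E$, gives item 1. The claim for $E$, applied at a zero of $g$, gives item 2. ∎

A zero $s\in\Omega^+$ gives a root $z=z_\nu(s)$ with $c\,\big|\ln|z|\big|\le K+1$. For $|k|\le c$, the number $z^k=\exp(k(\mathrm i\nu+s)/c)$ has modulus at most $e^{K+1}$. It can be approximated in polynomial time from an approximation of $s$, after reducing the imaginary part of the exponent modulo $2\pi$. So we obtain $a_i,b_j,w_r$, for $i,j,r<t$, to any polynomial number of bits.

## 6. Branching at a root

Let $z$ be a root of $A$ with $c\,\big|\ln|z|\big|\le K+1$. For every solution $P$ and all $i,j<t$, the numbers $|a_i(P)|$ and $|b_j(P)|$ are at most $H=nN^t3^{K+1}$. Put
$$H_1=2t^24^tH^2,\qquad H_2=16H_1H^2/\kappa^2.$$
Fix a rational $\eta=2^{-\operatorname{poly}(\ell)}$ such that
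$$\eta\le\kappa/4,\qquad t^2H_2\eta\le1,\qquad C\eta\le\gamma,\qquad BC\eta<\kappa.\tag{8}$$
This is possible because $B,C,\gamma,\kappa,H_2$ do not depend on $\eta$. Put $\varepsilon=\eta^{2t}$.

**Procedure $\operatorname{Branch}(V,z)$.**

1. Compute $\hat w_r$ with $|\hat w_r-w_r|\le\varepsilon$ for all $r<t$. Let $\mu$ be the least $r$ with $|\hat w_r|>\varepsilon$. If there is no such $r$, or if $|\hat w_\mu|<\kappa/2$, give up.
2. Compute $U=\operatorname{Filter}(V;\ a_ib_j\text{ for }i+j<\mu)$. If $U\ne V$, return the list $(U)$.
3. For $0\le\rho\le\mu$, put
$$f_\rho=\frac{a_\rho b_{\mu-\rho}}{w_\mu},\qquad V_\rho=\operatorname{Filter}(V;f_\rho-\lambda).$$
Return the list $(V_0,\dots,V_\mu)$.

Zero spaces are deleted from the returned list.

If the procedure does not give up, then
$$1\le\mu<t,\qquad |w_r|\le2\varepsilon\ \ (r<\mu),\qquad |w_\mu|\ge\kappa/4.\tag{9}$$
So all required approximations follow from Lemma 11 with one fixed $p=\operatorname{poly}(\ell)$. The procedure runs in time $\operatorname{poly}(\ell)$. If a listed number approximates several zeros in $\Omega^+$, the computation is a valid run for each of the corresponding roots.

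We first show that no solution is ever lost, even at a root that is not typical.

**Lemma 12.** If the procedure returns a list, every solution held by $V$ is held by a space in the list.

*Proof.* Let $V$ hold $P$. By Lemma 5, it suffices to prove that

- $|a_i(P)b_j(P)|\le\eta$ whenever $i+j<\mu$, and
- $|f_\rho(P)-1|\le\eta$ for some $\rho$.

Write $u_i=a_i(P)$, $v_j=b_j(P)$ and $\zeta=\eta^2$. Consider the polynomials
$$u(y)=\sum_{i<\mu}u_i\zeta^iy^i,\qquad v(y)=\sum_{j<\mu}v_j\zeta^jy^j.$$
For $r<\mu$, the coefficient of $y^r$ in $uv$ is $w_r\zeta^r$, by (6). By (9), its modulus is at most $2\varepsilon\le2\zeta^\mu$. Every other coefficient has modulus at most $tH^2\zeta^\mu$. Thus $\|uv\|_1\le2t^2H^2\zeta^\mu$.

By (T3), with the convention $M(0)=0$, we have for $i,j<\mu$
$$|u_iv_j|\zeta^{i+j}\le4^tM(u)M(v)\le4^t\|uv\|_1\le H_1\zeta^\mu.$$
For $i+j<\mu$ this gives $|u_iv_j|\le H_1\eta^2\le\eta$, which is the first assertion.

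For $\rho<\sigma$ we have $\rho+(\mu-\sigma)<\mu$, and so
$$|f_\rho(P)f_\sigma(P)|=\frac{|u_\rho v_{\mu-\sigma}|\,|u_\sigma v_{\mu-\rho}|}{|w_\mu|^2}\le H_2\eta^2.$$
By (6), the at most $t$ numbers $f_\rho(P)$ sum to 1. One of them has modulus at least $1/t$, so each of the others has modulus at most $tH_2\eta^2$. That one is therefore within $t^2H_2\eta^2\le\eta$ of 1. ∎

**Lemma 13.** Suppose that $z$ is typical. Then the procedure returns a list $\mathcal L$, and
$$\sum_{U\in\mathcal L}\Phi(U)\le\Phi(V).$$
If also $\Delta_V(z)=0$, every space in $\mathcal L$ is a proper subspace of $V$.

*Proof.* By (T4), the multiplicity of $z$ in $A$ is less than $t$. Each $w_r$ with $r<t$ is zero or has modulus at least $\kappa$. So Step 1 does not give up, and it finds $\mu=\operatorname{ord}_zA$.

If Step 2 returns, then $U$ is a proper subspace, and Lemma 7 gives the inequality. Assume from now on that $U=V$.

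For $i+j<\mu$ and each stored basis matrix $Y$, Lemma 5 gives $|(a_ib_j)(Y)|\le BC\eta<\kappa$. Since $z$ is typical, these values are zero:
$$a_ib_j=0\ \text{ on }V\qquad(i+j<\mu).\tag{10}$$

Fix $\rho$ with $V_\rho\ne0$. Lemma 5 and (8) give $\|f_\rho-\lambda\|_{V_\rho}\le\gamma$. For $i<\rho$ and any linear form $u$, we have the identity of quartic forms
$$f_\rho\cdot(a_iu)=w_\mu^{-1}\,(a_ib_{\mu-\rho})\cdot(a_\rho u).$$
By (10) and (2), every $T\in R(V_\rho)$ annihilates the right side. Lemma 6 now shows that $a_iu$ vanishes on $V_\rho$. Letting $u$ run over the coordinate forms, we see that $a_i$ vanishes on $L(V_\rho)$.

For $j<\mu-\rho$, the identity
$$f_\rho\cdot(b_ju)=w_\mu^{-1}\,(a_\rho b_j)\cdot(b_{\mu-\rho}u)$$
shows in the same way that $b_j$ vanishes on $L(V_\rho)$.

Thus every member of $\tau L(V_\rho)$ vanishes to order at least $\rho$ at $z$, and to order at least $\mu-\rho$ at $1/z$. So does $\Gamma_{V_\rho}$, which is a $\mathbb Q[x]$-combination of such members. Comparing orders at $z$ in (4), we get
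$$\operatorname{ord}_z\Gamma_{V_\rho}=\rho,\qquad \operatorname{ord}_{1/z}\Gamma_{V_\rho}=\mu-\rho,\qquad \Delta_{V_\rho}(z)\ne0.\tag{11}$$
In particular, $V_\rho\ne V$ if $\Delta_V(z)=0$.

It remains to prove the inequality. Let $F$ be the minimal polynomial of $z$.

Suppose $F$ is reciprocal. A rational polynomial then has the same order at $z$ and at $1/z$, so (11) forces $\rho=\mu/2$. The list has at most one member, and Lemma 7 applies.

Suppose $F$ is not reciprocal. Let $\alpha=\operatorname{ord}_z\Gamma_V$, $\alpha'=\operatorname{ord}_{1/z}\Gamma_V$ and $k=\operatorname{ord}_z\Delta_V$. By (4), $\mu=\alpha+\alpha'+k$. Since $\Gamma_V\mid\Gamma_{V_\rho}$, equation (11) gives $\alpha\le\rho\le\mu-\alpha'$. So the list has at most $k+1$ members.

For each member, $\Delta_{V_\rho}$ divides $\Delta_V$ and vanishes at neither $z$ nor $1/z$. Hence $\Phi(V_\rho)\le\Phi(V)/(k+1)$. ∎

## 7. The algorithm

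**Proof of Theorem 2.** Keep a worklist of nonzero reduced spaces. It starts with $\operatorname{Filter}(V_{\rm all})$, computed with no forms. If that space is zero, there are no solutions.

In each *round*, take a space $V$ from the worklist and do the following.

1. If $L(V)$ is one-dimensional, let $Q$ be a primitive integer vector spanning it. Any solution held by $V$ equals $\pm kQ$, where $k$ is an integer with $k^2\|Q\|_2^2=n$. Test these candidates, record the solutions, remove $V$, and end the round.
2. Otherwise compute $c$ and $A$ as in Section 4. If (5) fails, remove $V$ and end the round.
3. Otherwise choose $\nu\in\{0,\dots,7c-1\}$ uniformly at random. Compute the list of Lemma 11 and run Branch for each listed number. If some run returns a list, possibly empty, of proper subspaces of $V$, replace $V$ by the first such list. If no run does, keep $V$.

When the worklist is empty, output the recorded solutions. If this has not happened after $J=16m^5n^3$ rounds, start again.

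*Correctness.* By Lemmas 5, 11 and 12, at all times every solution is either recorded or held by a space on the worklist. This is true for all random choices. So the output is always correct.

*Running time.* All stored bases have norms at most $B$, so each round takes expected time $\operatorname{poly}(\ell)$. It suffices to show that an attempt ends within $J$ rounds with probability at least $1/2$.

Suppose that every index drawn in the attempt is clean. Then Branch is run only at typical roots. The spaces placed on the worklist form a rooted tree, in which the children of a space are the spaces that replace it.

Dimensions strictly decrease down the tree, so it has at most $t$ levels. By Lemmas 7 and 13, the sum of $\Phi$ over any level is at most $n^3$. Since $\Phi\ge1$, the tree has at most $tn^3$ nodes.

If the index drawn for $V$ is both clean and lucky, then some typical root of $\Delta_V$ equals $z_\nu(s)$ with $s\in\Omega$. By Lemmas 11 and 13, that round removes $V$ from the worklist.

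Call a round lucky if it draws a lucky index or draws no index. Count imaginary rounds after termination as lucky too. We have shown that if all indices are clean, the attempt ends after at most $tn^3$ lucky rounds.

Given any history, the next round is lucky with probability at least $1/(4m^3)$. So the expected number of rounds needed to see $tn^3$ lucky ones is at most $4m^3tn^3=J/4$. By Markov's inequality, more than $J$ rounds are needed with probability at most $1/4$.

By the choice of $K$, some index in the attempt fails to be clean with probability at most $1/4$. The attempt therefore succeeds with probability at least $1/2$. ∎

**Proof of Theorem 1.** We may assume $n\ge2$. Let $S$ consist of 0 and the given distances. Put
$$D=n+\sum_d(x^d+x^{-d}),$$
where the sum runs over the distances with multiplicity. Any Turnpike solution $X$ with $\min X=0$ lies in $S$. A set $X\subseteq S$ is a Turnpike solution exactly when $P=\sum_{a\in X}x^a$ satisfies $P\overline P=D$. Apply Theorem 2 and keep the polynomials with coefficients in $\{0,1\}$. ∎

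**Proof of Corollary 3.** We use the standard device of replacing the distances by integers with the same additive relations; compare [El].

Let $d_1<\dots<d_r$ be the distinct distances. Consider the linear program
$$y_1\ge1,\qquad y_{i+1}\ge y_i+1,\qquad y_i+y_j=y_k\ \text{ whenever }d_i+d_j=d_k.$$
A large multiple of $(d_i)$ is feasible. By (T1), after clearing denominators, we find an integer solution with $\operatorname{poly}(n)$ bits.

Replace each $d_i$ by $y_i$, keeping multiplicities. Let $X$ be a real solution with minimum 0. For $0<a<b$ in $X$, the identity $a+(b-a)=b$ is one of the recorded relations. So the substitution, with $0\mapsto0$, maps $X$ to a solution of the integer instance.

List the integer solutions by Theorem 1. Undo the substitution on each, and test it against the real input. ∎

## 8. Splits reconstruction with few distinct weights

**Proof of Theorem 4.** We reduce from Multicolored Clique, which is W[1]-hard [FHRV]. The input is a graph with $k$ color classes, each with vertices numbered $1,\dots,h$. The question is whether some clique meets every class.

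*Step 1: a vector sum problem.* This step is a standard encoding. Use one coordinate for each color $i$, one for each unordered pair $\{i,j\}$, and one for each ordered pair $(i,j)$ of distinct colors. There are $d=k+3\binom k2$ coordinates.

- Vertex $y$ of color $i$ gives a vector with 1 at $i$ and $y$ at every $(i,j)$.
- An edge between vertex $y$ of color $i$ and vertex $y'$ of color $j$ gives a vector with 1 at $\{i,j\}$, $h-y$ at $(i,j)$, and $h-y'$ at $(j,i)$.

All other entries are zero. The target $b$ is 1 on the first two kinds of coordinates and $h$ on the third.

A subfamily sums to $b$ exactly when it consists of the vertices and edges of a multicolored clique. It then has $s=k+\binom k2$ members. Let $r$ be the total number of vectors and $u$ their sum. Write $|v|$ for the sum of the entries of $v$.

*Step 2: two chains.* Our instance has one vertex heavier than all the others together. The split of an edge is then the weight of the side that avoids this vertex.

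So a path exists exactly when the splits can be partitioned into two strictly increasing chains whose steps form the multiset of the other weights. The *steps* of a chain are its consecutive differences, starting from 0.

*Step 3: blocks.* Put $W=6d$. For each vector $v$, build an interval, called a block, with $q=4|v|+2$ interior points. Its consecutive gaps are
$$W/2,\ g_1,\ \dots,\ g_{q-1},\ W/2.$$
Among the $|v|$ gaps $g_3,g_7,\dots,g_{q-3}$, exactly $v_j$ have length $W+j$, for each $1\le j\le d$. Every other $g_i$ equals $W$.

Place the blocks end to end, starting at 0. The splits are the interior points, once each, and the right ends of the blocks, twice each. Both chains must therefore contain the right end of every block.

Within a block, a *run* is a maximal sequence of consecutive interior points in the same chain. Call the block *on* if its runs have lengths $2,2,\dots,2$. Call it *off* if they have lengths $1,2,\dots,2,1$.

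The first two rows of the table count the steps inside an on block and an off block. The last row defines the multiplicities of the light weights in our instance.

| Weight | $W/2$ | $3W/2$ | $5W/2$ | $W$ | $3W$ | $W+j$ | $3W+j$ |
|---|---|---|---|---|---|---|---|
| On | $2$ | $0$ | $2$ | $\lvert v\rvert+1$ | $\lvert v\rvert-1$ | $v_j$ | $v_j$ |
| Off | $2$ | $2$ | $0$ | $2\lvert v\rvert$ | $0$ | $0$ | $2v_j$ |
| Instance | $2r$ | $2(r-s)$ | $2s$ | $2\lvert u\rvert-\lvert b\rvert+s$ | $\lvert b\rvert-s$ | $b_j$ | $2u_j-b_j$ |

Suppose a subfamily sums to $b$. Turn its $s$ blocks on and all other blocks off. The steps then have exactly the prescribed multiplicities. In particular, if some prescribed multiplicity is negative, there is no clique, and we output a fixed no-instance.

Conversely, suppose the two chains exist, and consider one block.

A run of length at least 3 forces the other chain to take a step of length at least $7W/2$. This exceeds the largest light weight, $3W+d$. A run of length 1, other than the first or last run, forces a step of length in $[2W,2W+2d]$. This interval contains no light weight.

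So all runs have length 2, except that the first and last may have length 1. Since $q$ is even, the block is on or off. Counting the steps of length $W+j$, for each $j$, shows that the vectors of the on blocks sum to $b$.

The instance has at most $2d+6=O(k^2)$ distinct weights, and all its numbers are polynomially bounded. ∎
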